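\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Saturated ferromagnetism from a holonomic constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study electrons in three-dimensional space which move in a smooth periodic potential and repel each other through a screened Coulomb force. The Hamiltonian does not act on the spins. For an explicit potential with deep minima on the cubic lattice, and three electrons for every four minima, we prove that the ground state has maximal total spin and is unique up to spin rotations. The parameters do not depend on the size of the sample, and no band projection or ultraviolet cutoff is used. The proof rests on a stability theorem for a ferromagnetic Hubbard model coupled to infinitely many excited orbitals.
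\end{abstract}

\noindent\textbf{I. INTRODUCTION}
\medskip

The forces which align the spins in a ferromagnet are far too strong to be of magnetic origin. Since Heisenberg (1928) they have been attributed to the electric repulsion between the electrons, combined with the Pauli principle. If this is right, ferromagnetism must already occur for Hamiltonians of the form
\begin{equation}\label{HN}
H_N=\sum_{i=1}^N\bigl(-\Delta_i+V(r_i)\bigr)+\alpha\sum_{i<j}v(r_i-r_j),
\end{equation}
where $V$ is periodic, $v$ is repulsive, and the spin enters only through the antisymmetry of the wave function. The question is whether, for fixed $V$, $v$, $\alpha$ and fixed positive density, the ground states can have a total spin proportional to $N$ in arbitrarily large samples. A derivation of ferromagnetism in a model of a realistic quantum system is one of the problems listed by Simon (1984).

On the line the answer is negative (Lieb and Mattis (1962)). Most positive results concern lattice models, and are reviewed by Tasaki (2020). Thouless (1965) and Nagaoka (1966) treated a single hole with infinite repulsion, and Lieb (1989) found ferrimagnetism on unbalanced bipartite lattices. Mielke (1991) and Tasaki (1992) proved saturated ferromagnetism for flat bands. For nearly flat bands, Tasaki (1996) proved stability against a single spin flip under general perturbations of the hopping, and Tasaki (2003) determined the ground states for a special family of hoppings. Tanaka and Tasaki (2016) obtained metallic examples, with some parameters sent to infinity.

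The results we know in the continuum concern single atoms (Friesecke and Goddard (2009)), impenetrable particles which can undergo only even permutations (Aizenman and Lieb (1990)), or interactions projected on flat bands (Becker \emph{et al.} (2023)). We are not aware of an earlier proof for \eqref{HN} itself.

Our starting point is the idea of Dell'Antonio and Tenuta (2006), who built on Froese and Herbst (2001), of producing the dynamics on a graph from a Schr\"odinger operator with a strong constraining potential $\varepsilon^{-2}W$. One subtracts the divergent zero-point energy and passes to Dirichlet regions much wider than the oscillator length $\varepsilon^{1/2}$. The excited oscillator modes then decouple, because their distance in energy diverges. We apply this to many electrons, with the vertices of the cubic graph as the constraint. Let
\begin{equation}\label{pot}
\begin{gathered}
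V=\varepsilon^{-2}W+2\beta s,\qquad
W(r)=\pi^{-2}\sum_{j=1}^3\sin^2\pi r^{(j)},\qquad
v(r)=\frac{e^{-\mu|r|}}{|r|},\\
s(r)=\tfrac14(1+c_1c_2+c_2c_3+c_1c_3),\qquad c_j=\cos\pi r^{(j)} .
\end{gathered}
\end{equation}
We prove that for every screening length $1/\mu$ there are $\varepsilon,\beta,\alpha>0$ with the following property. \emph{In every periodic box of even side $L\ge6$, the ground states of \eqref{HN} with $N=3L^3/4$ form a single multiplet of spin $N/2$.} This answers the question above for screened repulsion. We do not treat the unscreened case $\mu=0$ or positive temperature, and our wells are much deeper than those of a real solid.

The limit $\varepsilon\to0$ gives a Hubbard model in which the potential $s$ keeps one corner of every square empty. The electrons on the other three corners can move around the square. This permutation is even, so it favours parallel spins, as explained by Thouless (1965).

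Tight-binding limits for one particle are well understood (Harrell (1979), Shapiro and Weinstein (2022)). Here, however, $\varepsilon$ must stay fixed while $L\to\infty$. The error in the energy then grows like $L^3$, while a spin wave costs only $L^{-2}$. Moreover, $n$ electrons in one cell have a repulsion of order $n^2$ and a kinetic energy of order $n^{5/3}$, so the interaction is not uniformly small relative to the kinetic energy.

We deal with the second difficulty by placing the repulsion between excited electrons in the unperturbed operator, where its sign helps. For the first, we remove exactly all the error terms which act on the polarized state. By spin symmetry, what remains is bounded by a small multiple of the exchange and excitation energies.

Several tools are borrowed. The finite-order normal form is that of Datta \emph{et al.} (1996) and Bravyi \emph{et al.} (2011). The fixed point equation goes back to Kirkwood and Thomas (1983), Datta and Kennedy (2002) and Yarotsky (2004). The use of two successive similarity transformations comes from coupled cluster theory (Arponen (1983)). Relative bounds for terms which annihilate the local ground states were used for gapped systems by Bravyi \emph{et al.} (2010).

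In section II we prove a stability theorem on the cubic graph, allowing an infinite-dimensional space of excited states at each vertex. In section III we show that \eqref{HN} is the restriction to an invariant subspace of a Hamiltonian covered by that theorem.

\bigskip
\noindent\textbf{II. STABILITY OF A FERROMAGNET ON THE CUBIC GRAPH}
\medskip

Let $L\ge6$ be even and let $\Lambda=(\mathbb Z/L\mathbb Z)^3$, with nearest-neighbour bonds. A site is \emph{vacant} if its three coordinates have the same parity, and \emph{filled} otherwise. Every plaquette (elementary square) has exactly one vacant corner, and there are $N_0=3L^3/4$ filled sites.

The site $x$ carries the one-particle space $(\mathbb C\oplus\mathfrak k_x)\otimes\mathbb C^2$. The first summand is the \emph{low orbital}, with annihilation operators $c_{x\sigma}$, occupation number $n_x$ and $D_x=n_{x\uparrow}n_{x\downarrow}$. On the space $\mathfrak k_x$ of \emph{excited orbitals} we are given a self-adjoint operator $k_x\ge1$ with compact resolvent. The number of excited electrons at $x$ is $N_x$. For $U\ge2$ put
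\[
K_x=1+UD_x+\dG(k_x).
\]
Let $e_x$ be the operator which equals $\inf\operatorname{spec}K_x$ on each joint eigenspace of $D_x$ and $N_x$. For $X\subset\Lambda$, let $K_X$, $e_X$, $N_X$ be the sums over $x\in X$, and let
\[
M_X=(e_XK_X)^{1/2},\qquad\text{so that}\qquad 1+N_X\le M_X\le K_X .
\]

Unbounded operators are considered on the space $\mathcal D$ of vectors in $D(K_\Lambda)$ with finitely many particles. An operator on the fermionic Fock space of $X$ is \emph{invariant} if it commutes with the particle number and the total spin. It is then also regarded as an operator on the Fock space of $\Lambda$. Invariant operators with disjoint supports commute.

Let $\Pi^\circ_x$ project on $n_x=1$ if $x$ is filled, and on $n_x=0$ if $x$ is vacant. Let $\Pi_x$ require in addition $N_x=0$, and let $\Pi_X^\circ$, $\Pi_X$ be the products over $X$. We denote by $P_X\le\Pi_X$ the projection on the states of $\operatorname{Ran}\Pi_X$ in which the spin of $X$ is maximal. In the Fock space of $X$ its range is one multiplet, generated by the vector $\Omega_X$ with all spins up. We write $\Omega=\Omega_\Lambda$.

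The unperturbed Hamiltonian is
\[
H_0=\sum_xH_x+\sum_{\{x,y\},\,x\ne y}V_{xy},\qquad H_x=E_x+UD_x+\dG(k_x)+V_{xx},
\]
where $E_x=1-n_x$ on filled sites and $E_x=n_x$ on vacant ones. Each $V_{xy}=V_{yx}\ge0$ is invariant, acts only on the excited electrons at $x$ and $y$, commutes with $N_x$ and $N_y$, and vanishes when $N_xN_y=0$. Thus
\begin{equation}\label{onsite}
H_x\Pi_x=0,\qquad 1-\Pi_x\le H_x,\qquad K_x-1\le2H_x .
\end{equation}

Fix $\kappa>0$, and let $\ell(X)$ be the least number of bonds of a connected subgraph containing $X$. We assume that, for $x\neq y$ and some numbers $v_{xy}=v_{yx}$,
\begin{equation}\label{V}
\norm{V_{xy}\psi}\le v_{xy}\norm{N_yM_x\psi},\qquad \sup_x\sum_{y\ne x}e^{\kappa\ell(\{x,y\})}v_{xy}\le1 .
\end{equation}

For a bond $b=\{x,y\}$, the hopping without double occupancy is
\[
\theta_b=-(1-D_x)(1-D_y)\sum_\sigma(c^*_{x\sigma}c_{y\sigma}+c^*_{y\sigma}c_{x\sigma})(1-D_x)(1-D_y).
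\]

A \emph{term} with support $X$ is an invariant operator $G$ on the Fock space of $X$ which changes each $N_x$ by a definite amount. We put
\[
[G]=\max\{\norm{GM_X^{-1}},\norm{G^*M_X^{-1}}\},\qquad [G]'=\norm{K_X^{-1/2}GK_X^{-1/2}} .
\]
By interpolation $[G]'\le[G]$. We write $[G]^\uparrow$ for $[G]$ computed on the subspace where all spins are up.

An \emph{interaction} is a family of terms $G_j$ with supports $X_j$, and the same letter denotes its sum. Its norm is
\[
\norm{G}_a=\sup_x\sum_{j:\,x\in X_j}w_a(X_j)[G_j],\qquad w_a(X)=e^{a|X|+\kappa\ell(X)},
\]
and $\norm G'_a$, $\norm G^\uparrow_a$ are defined likewise. The weight increases with $X$, and $w_a(X\cup Y)\le w_a(X)w_a(Y)$ if $X\cap Y\neq\emptyset$.

In this section, constants depend only on $\kappa$ and on the number $C_0$ below.

\begin{theo}\label{lattice}
Given $\kappa,C_0>0$, there are $t_0,c>0$ with the following property. Let $0<t\le t_0$ and
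\[
H=H_0+t\sum_b\theta_b+B+F,
\]
where the interactions $B$ and $F$ satisfy
\begin{equation}\label{hyp}
\norm B_8\le C_0,\qquad\norm B_8^\uparrow=0,\qquad\norm B'_8+\norm F_8\le C_0t^5 .
\end{equation}
Suppose that, for each particle number, $H_0$ and $H$ are self-adjoint on $D(K_\Lambda)$.

Then the lowest energy $E$ of $H$ on the whole Fock space is attained on exactly one multiplet, which has $N_0$ particles and spin $N_0/2$. Every eigenvalue with $N_0$ particles and spin $S$ is at least $E+ct^4(N_0/2-S)/L^2$.
\end{theo}

\begin{rem}
One may take $\mathfrak k_x=\{0\}$, $U\ge t^{-8}$, and put in $B$ the hopping which involves double occupancy. The theorem then says that the cubic Hubbard model with this on-site potential is a saturated ferromagnet. It remains so under all sufficiently small invariant perturbations, periodic or not.
\end{rem}

The proof uses three lemmas. The reference operator is
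\[
H_*=H_0+\sum_p(1-P_p),
\]
where $p$ runs over the plaquettes. On $\operatorname{Ran}\Pi_\Lambda$ it is a Heisenberg ferromagnet: there $1-P_p=\frac23\sum(\frac14-\boldsymbol S_x\cdot\boldsymbol S_y)$, with the sum over the three pairs of filled corners.

\begin{lem}\label{relative}
\emph{(i)} If every term $G_j$ of $G$ satisfies $G_jP_{X_j}=P_{X_j}G_j=0$, then $|\langle\psi,G\psi\rangle|\le C\norm G_0'\langle\psi,H_*\psi\rangle$. Here the $G_j$ need not change the $N_x$ by definite amounts.

\emph{(ii)} $\ker H_*=\operatorname{Ran}P_\Lambda$. On states with $N_0$ particles and spin $S$ we have $H_*\ge c(N_0/2-S)/L^2$.
\end{lem}

\begin{proof}
Let $x,y$ be filled sites at graph distance $n$. Follow the shortest path which changes the three coordinates in turn, and cover it with a chain $\mathcal C_{xy}$ of at most $Cn$ plaquettes, consecutive ones sharing a side.

Every side contains a filled site. Hence, if $\Pi_z=1$ along the chain, the transposition $\pi_{xy}$ of the spins at $x$ and $y$ is a product of transpositions inside these plaquettes, each plaquette being used at most twice. Otherwise $P_p=0$ for some $p$ in the chain. The triangle and Schwarz inequalities give
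\begin{equation}\label{chain}
1-P_{\{x,y\}}\le Cn\sum_{p\in\mathcal C_{xy}}(1-P_p).
\end{equation}

For $n$ spins with total spin $S$ we have
\begin{equation}\label{casimir}
\sum_{i<j}(1-\pi_{ij})=(n/2-S)(n/2+S+1).
\end{equation}
Therefore $1-P_X\le\sum_{x\in X}H_x+\sum(1-P_{\{x,y\}})$, the last sum being over ordered pairs of filled sites of $X$.

By \eqref{onsite}, the form of a term with support $X$ is bounded by $[G_j]'$ times that of $|X|(1-P_X)+2\sum_{x\in X}H_x$. We have just bounded this operator by a power of $1+\ell(X)$ times the sum of all $H_x$ and $1-P_p$ within distance $C(1+\ell(X))$ of $X$. The weight $e^{\kappa\ell(X)}$ absorbs all these powers, and (i) follows.

The kernel of $H_*$ is determined by \eqref{chain}. For the last claim, apply \eqref{casimir} to all $N_0$ electrons. The number of electrons on sites with $\Pi_x=0$ is at most $CH_0$, so the pairs containing one of them contribute at most $CN_0H_0$. Each plaquette belongs to at most $CL^4$ chains, so the other pairs contribute at most $CL^5H_*$. Divide by $N_0/2$.
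\end{proof}

\begin{lem}\label{normal}
For small $t$ there is an invariant unitary $e^A$, preserving $\mathcal D$, such that
\[
e^AHe^{-A}=\mathrm{const}+H_0+Z+B_1+F_1 .
\]
Here $B_1,F_1$ satisfy \eqref{hyp} with index $7$ and a larger constant. The terms of $Z$ are self-adjoint and annihilate $\Omega$, and
\begin{equation}\label{main}
\norm Z_7\le Ct,\qquad H_0+Z\ge ct^4H_* .
\end{equation}
\end{lem}

\begin{proof}
Give each bond its own variable $t_b$ and put $\theta=\sum t_b\theta_b$. For a multiset $\boldsymbol b$ of at most four bonds, let $t^{\boldsymbol b}$ be the corresponding monomial, $X$ the set of its endpoints and $E_X=\sum_{x\in X}E_x$.

We define $A=\sum t^{\boldsymbol b}A_{\boldsymbol b}$ by induction on the degree. Let $R_{\boldsymbol b}$ be the coefficient of $t^{\boldsymbol b}$ in $e^A(E_\Lambda+\theta)e^{-A}$, computed with the parts of $A$ of lower degree. It is supported in $X$, and vanishes unless the bonds form a connected graph. Set
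\[
A_{\boldsymbol b}=E_X^{-1}(1-\Pi^\circ_X)R_{\boldsymbol b}\Pi^\circ_X-\text{adjoint}.
\]
All these operators commute with every $D_x$. So $E_X$ is inverted only on states without double occupancy, where $E_X\ge1-\Pi_X^\circ$, and nothing depends on $U$. The new coefficient of $t^{\boldsymbol b}$ is
\[
Z_{\boldsymbol b}=R_{\boldsymbol b}+[A_{\boldsymbol b},E_X]=\Pi^\circ_XR_{\boldsymbol b}\Pi^\circ_X+(1-\Pi^\circ_X)R_{\boldsymbol b}(1-\Pi^\circ_X).
\]

The operator $R_{\boldsymbol b}$ is a combination of products of the $\theta_b$, $b\in\boldsymbol b$, and of functions of the $n_x$. Suppose that $\boldsymbol b$ is not the boundary of a plaquette. Since $L\ge6$, its bonds form a tree.

To restore the occupation numbers, each bond of the tree must be crossed equally often in the two directions. Thus $Z_{\boldsymbol b}\Pi_X^\circ=0$ unless each bond occurs an even number of times, in which case the tree is a path of at most two bonds. Hopping to empty sites preserves the order of the electrons along a path. Hence $Z_{\boldsymbol b}\Pi_X^\circ$ is a scalar multiple of $\Pi_X^\circ$.

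Now let $\boldsymbol b$ be the boundary of the plaquette $X$. Keep only its four variables and compute modulo their squares. By the previous paragraph, $\Psi=e^{-A}\Pi_X^\circ$ satisfies
\[
(E_X+\theta)\Psi=t^{\boldsymbol b}Z_{\boldsymbol b}\Pi_X^\circ .
\]
With $Q=E_X^{-1}(1-\Pi_X^\circ)$ this gives $\Psi=\sum_{j\ge0}(-Q\theta)^j\Pi_X^\circ\Psi$, and therefore
\[
t^{\boldsymbol b}Z_{\boldsymbol b}\Pi_X^\circ=\Pi_X^\circ\theta\Psi=-\Pi_X^\circ\theta(Q\theta)^3\Pi_X^\circ .
\]
In the last product the empty corner goes once around the square, in either direction. The three intermediate states have $E_X=2$. The electrons undergo a cyclic permutation $\varpi^{\pm1}$, which is even and produces no fermionic sign. So
\[
Z_{\boldsymbol b}\Pi_X^\circ=-\tfrac18(\varpi+\varpi^{-1})\Pi_X^\circ .
\]
This equals $-1/4$ for spin $3/2$ and $1/8$ for spin $1/2$.

Put $t_b=t$, subtract from each $Z_{\boldsymbol b}$ its eigenvalue on $\Omega$, and let $Z=\sum t^{\boldsymbol b}Z_{\boldsymbol b}$. Since $1-\Pi_X\le\sum_{x\in X}H_x$, we obtain
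\[
Z\ge-CtH_0+\tfrac38t^4\sum_p(1-P_p),
\]
which proves \eqref{main}.

The terms of $A$ have bounded range and operator norm $O(t)$, and they commute with all $K_x$ and $e_x$. Summing over overlapping supports gives
\[
\norm{[A,G]}_{a-\sigma}\le Ct\sigma^{-1}\norm G_a\qquad(0<\sigma\le1,\ a\le8),
\]
and the same holds for the other two norms. With $\sigma=1/n$, the $n$-th summand of the commutator series for $e^AGe^{-A}$ has norm at most $(Ct)^n\norm G_8$ at index $7$.

This controls $B_1=e^ABe^{-A}$ and $e^AFe^{-A}$. Finally, $[A,H_0]=[A,E_\Lambda]$ consists of bounded terms. So the part of $e^A(H_0+\theta)e^{-A}$ of degree at least five has norm $O(t^5)$, and we include it in $F_1$.
\end{proof}

The next lemma makes $\Omega$ an exact eigenvector. Its equation involves only states with all spins up, where $H_0$ has a gap.

\begin{lem}\label{dress}
There is $\eta>0$ such that the following holds for $4\le a\le8$. Let $G=G_0+G_1$ be an interaction such that the terms of $G_0$ annihilate $\Omega$, $\norm G^\uparrow_a\le\eta$ and $\delta:=\norm{G_1}_a\le\eta$. Then there is a bounded, nilpotent, invariant operator $T$, with $T^*\Omega=0$ and with $T,T^*$ preserving $\mathcal D$, such that $\Omega$ is an eigenvector of
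\[
e^{-T}(H_0+G)e^T=H_0+G+G_2,\qquad\norm{G_2}_{a-2}\le C(1+\norm G_a)\delta .
\]
\end{lem}

\begin{proof}
Let $X\neq\emptyset$. Let $f$ be a vector in the Fock space of $X$ with all spins up, with as many particles as $\Omega_X$, and with $\Pi_xf=0$ for all $x\in X$. Then $f$ and $\Omega_X$ are highest weight vectors of the same spin. So there is a unique invariant operator $T(f)$ with
\begin{equation}\label{Tf}
T(f)=T(f)P_X,\qquad T(f)\Omega_X=f .
\end{equation}
It is linear in $f$ and has norm $\norm f$. Two such operators commute, and their product is zero if their supports meet.

A \emph{cluster} $\nu$ is a set $X_\nu\ne\emptyset$ together with values of $N_x$ for $x\in X_\nu$. Let $\mathcal E_\nu$ be the corresponding space of vectors $f$. The spaces $T(\mathcal E_\nu)\Omega$ and $\mathbb C\Omega$ form a finite orthogonal decomposition of the spin-up states with $N_0$ particles. Each is invariant under $H_0$, and by \eqref{onsite} we have $K_{X_\nu}\le3H_0$ on $\mathcal E_\nu$.

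We look for $T=\sum_\nu T_\nu$, where $T_\nu=T(\tau_\nu)$ and $\tau_\nu\in\mathcal E_\nu\cap\mathcal D$. We use the complete norm
\[
\tn\tau=\sup_x\sum_{\nu:\,x\in X_\nu}w_{a-2}(X_\nu)\norm{H_0\tau_\nu}.
\]
Any such $T$ is bounded, nilpotent and invariant, $T$ and $T^*$ preserve $\mathcal D$, and $T^*\Omega=0$.

For $\tau_\nu\ne0$ and $Y\cap X_\nu\ne\emptyset$ put
\[
m_Y(\nu)=\langle\tau_\nu,K_{Y\cap X_\nu}\tau_\nu\rangle/\norm{\tau_\nu}\ \ge\ \norm{\tau_\nu},
\]
and put $m_Y(\nu)=0$ otherwise. This quantity is additive in $Y$, and $m_{X_\nu}(\nu)\le3\norm{H_0\tau_\nu}$. Hence, for any numbers $z_Y\geq0$,
\begin{equation}\label{sums}
\begin{aligned}
\sum_\nu w_{a-2}(X_\nu)m_Y(\nu)&\le3|Y|\,\tn\tau,\\
\sum_Yz_Ym_Y(\nu)&\le3\norm{H_0\tau_\nu}\sup_y\sum_{Y\ni y}z_Y .
\end{aligned}
\end{equation}

When $Y$ meets $X_\nu$ we also have
\begin{equation}\label{MT}
\norm{M_YT_\nu\psi},\ \norm{M_YT_\nu^*\psi}\ \le\ m_Y(\nu)\norm{M_Y\psi}.
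\end{equation}
To see this, let $r=m_Y(\nu)/\norm{\tau_\nu}\ge1$ and $Y'=Y\setminus X_\nu$. By spin symmetry, $T_\nu^*K_{Y\cap X_\nu}T_\nu=r\norm{\tau_\nu}^2P_{X_\nu}$. On the range of $T_\nu$, the operator $e_{Y\cap X_\nu}$ is a number not exceeding $r$. So
\[
\norm{M_YT_\nu\psi}^2\le\norm{\tau_\nu}^2\langle\psi,(r+e_{Y'})(r+K_{Y'})\psi\rangle\le m_Y(\nu)^2\norm{M_Y\psi}^2 .
\]
For $T^*_\nu$, note that $K_x=e_x=1$ on its range for all $x\in X_\nu$.

\emph{Conjugation of $H_0$.} We have $T_\nu H_x=T_\nu V_{xy}=0$ if $x\in X_\nu$. Consequently
\begin{equation}\label{H0T}
e^{-T}H_0e^T=H_0+\sum_\nu T(H_0\tau_\nu)+\sum_\nu\sum_{x\in X_\nu,\,y\notin X_\nu}V_{xy}T_\nu+V^{(2)},
\end{equation}
where
\[
V^{(2)}=\sum_{\{x,y\},\,x\neq y}\ \sum_{X_\nu\ni x,\,X_{\nu'}\ni y}V_{xy}T_\nu T_{\nu'} .
\]
The terms $V_{xy}T_\nu$ in \eqref{H0T} annihilate $\Omega$, because $N_y\Omega=0$. By \eqref{V},
\[
[V_{xy}T_\nu]\le v_{xy}m_x(\nu),\qquad\norm{V_{xy}T_\nu T_{\nu'}}\le v_{xy}m_x(\nu)m_y(\nu').
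\]
By \eqref{sums}, the three corrections in \eqref{H0T} have norms at most $\tn\tau$, $C\tn\tau$ and $C\tn\tau^2$ at index $a-2$. Observe that the repulsion inside a cluster is part of $H_0\tau_\nu$ and never has to be small.

\emph{Conjugation of $G$.} Let $G_j$ have support $Y$. Only clusters meeting $Y$ contribute to $e^{-T}G_je^T$, which is the sum of the terms
\begin{equation}\label{prod}
\frac{(-1)^p}{p!\,(n-p)!}\,T_{\nu_1}\cdots T_{\nu_p}\,G_j\,T_{\nu_{p+1}}\cdots T_{\nu_n}.
\end{equation}
By \eqref{MT}, the product of operators in \eqref{prod} has $[\,\cdot\,]$ at most $[G_j]\prod_im_Y(\nu_i)$.

Applied to $\Omega$, this product gives a vector of norm at most $|Y|\,[G_j]^\uparrow\prod_im_Y(\nu_i)$. The vector has components in at most $2^{|Y|}$ clusters, all contained in $Y\cup\bigcup_iX_{\nu_i}$. Indeed its numbers $N_x$ are determined, and so are the values of $\Pi_x$ outside $Y$.

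We now sum, with weights, over the products whose support contains a given site. If the site is in $Y$, we use the first inequality of \eqref{sums} for all the clusters. If it is in $X_{\nu_i}$, we use the first inequality for the other clusters and then the second for $\nu_i$. We also use $2^{|Y|}|Y|^{n+1}\le(n+1)!\,e^{2|Y|}$.

It follows that the part of $e^{-T}Ge^T$ of degree $n$ has norm at most $C(C\tn\tau)^n\norm G_a$ at index $a-2$. Its action on $\Omega$, projected on $\Omega^\perp$ and multiplied by $H_0^{-1}$, has $\tn\cdot$ at most $C(C\tn\tau)^n\norm G_a^\uparrow$. All these estimates hold also with a different $\tau$ in each factor.

\emph{The fixed point.} By \eqref{H0T}, $\Omega$ is an eigenvector precisely when
\[
\tau=\Phi(\tau):=-H_0^{-1}\bigl(V^{(2)}\Omega+e^{-T}Ge^T\Omega\bigr)^\perp .
\]
We have $\tn{\Phi(0)}\le C_1\delta$. On the ball of radius $2C_1\delta$, the multilinear estimates bound the Lipschitz constant of $\Phi$ by $C(\eta+\delta)$. For small $\eta$ there is therefore a fixed point in this ball, and the bound on $G_2$ follows.
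\end{proof}

\begin{proof}[Proof of theorem \ref{lattice}]
Drop the constant in lemma \ref{normal}. Apply lemma \ref{dress} with $G_0=Z+B_1$, $G_1=F_1$ and $a=7$. We obtain $H'=H_0+Z+B_1+F_2$, with $\norm{F_2}_5\le Ct^5$ and $H'\Omega=E\Omega$ for some $E$.

Apply the lemma again to the formal adjoint of $H'$, and call the resulting operator $T'$. Then
\[
H''=e^{T'^*}H'e^{-T'^*}=H_0+Z+B_1+F_3,\qquad\norm{F_3}_3\le Ct^5 .
\]
Now $\Omega$ is an eigenvector of $H''^*$, and $H''\Omega=E\Omega$ because $T'^*\Omega=0$. The operator $H''$ is similar to $H$ through an invariant map which preserves $\mathcal D$, so $E$ is real. The operators $H_0$, $Z$, $B_1$ and $B_1^*$ annihilate $\Omega$. Hence $F_3\Omega=F_3^*\Omega=E\Omega$.

For a term $G$ of $F_3$ with support $X$, use \eqref{Tf} to write
\[
G\Omega=z\Omega+\sum_{\emptyset\neq Y\subset X}T(f_Y)\Omega,\qquad
G^*\Omega=\bar z\Omega+\sum_{\emptyset\neq Y\subset X}T(f'_Y)\Omega .
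\]
Replace $G$ by
\[
\widetilde G=G-z-\sum_YT(f_Y)-\sum_YT(f'_Y)^* .
\]
Both $\widetilde G$ and $\widetilde G^*$ annihilate $\Omega_X$. Being invariant, they annihilate $\operatorname{Ran}P_X$. Also $[\widetilde G]'\le Ce^{|X|}[G]$.

For each $Y$, the vectors $f_Y$ coming from all the terms of $F_3$ add up to zero, and so do the $f'_Y$. The operators $\widetilde G$ therefore add up to $F_3-E$.

Lemma \ref{relative}(i) applies to this sum. It applies also to $B_1$, whose terms are invariant and vanish on spin-up states. Together with \eqref{main}, this gives
\[
\operatorname{Re}\langle\psi,(H''-E)\psi\rangle\ge(ct^4-Ct^5)\langle\psi,H_*\psi\rangle,\qquad\psi\in\mathcal D .
\]
For each particle number $H$ has compact resolvent. Choose $t_0$ small, insert the transformed eigenvectors of $H$, and use lemma \ref{relative}(ii).
\end{proof}

\bigskip
\noindent\textbf{III. ELECTRONS IN A CONSTRAINING POTENTIAL}
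\medskip

Let $\mathbb T_L=(\mathbb R/L\mathbb Z)^3$. We consider \eqref{HN} and \eqref{pot} on $\bigwedge^NL^2(\mathbb T_L;\mathbb C^2)$, with $v$ replaced by its periodization $v_L(r)=\sum_{n\in\mathbb Z^3}v(r+Ln)$.

The operator $-\Delta+\varepsilon^{-2}W$ is a sum of three copies of
\[
h_1=-\frac{d^2}{dr^2}+\frac{\sin^2\pi r}{\pi^2\varepsilon^2}.
\]
Let $\psi_0>0$ be the periodic ground state of $h_1$, normalized in $L^2(0,1)$, and put
\[
\lambda=\Bigl(\int_0^1\psi_0^{-2}\,dr\Bigr)^{-1}.
\]

\begin{theo}\label{continuum}
For every $\mu>0$ there are $t_0,c>0$ with the following property. Let $0<t\le t_0$ and $U\ge t^{-8}$. For all sufficiently small $\varepsilon$, depending only on $\mu,t,U$, set
\[
\beta=\lambda/t,\qquad\alpha=U\beta\sqrt{\pi\varepsilon/2}.
\]
Then, for every even $L\ge6$ and $N=3L^3/4$, the ground states of $H_N$ form a single multiplet of spin $N/2$. The lowest energy $E(S)$ with total spin $S$ satisfies
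\[
E(S)-E(N/2)\ge c\,\beta t^4\,\frac{N/2-S}{L^2}.
\]
\end{theo}

\begin{rem}
The coupling $\alpha$ depends continuously on $\varepsilon$ and tends to zero with it. So every sufficiently weak screened Coulomb repulsion produces ferromagnetism in a suitable potential of the form \eqref{pot}.
\end{rem}

From now on $\mu,t,U$ are fixed, and $o(1)$ refers to $\varepsilon\to0$, uniformly in $L$. We use the norm $\norm f_1=\norm f+\varepsilon^{1/2}\norm{\nabla f}$. Let $w^0$ be the normalized product of $e^{-r^2/2\varepsilon}$ and a fixed even cutoff which equals $1$ near $0$ and is supported in $(-1/4,1/4)$. A subscript $n$ on a function of one variable denotes translation by $n$.

The following form of the tight-binding limit is essentially known (Kohn (1959), Harrell (1979)). We prove it to record the uniformity we need.

\begin{lem}\label{band}
We have $\lambda\to0$. The lowest band of $h_1$ has width $o(1)$ and is followed by a gap of length $(2+o(1))/\varepsilon$. It has an orthonormal basis formed by the translates of a real function $w$. For every fixed $\gamma>0$, uniformly in $n$,
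\begin{gather*}
\norm{w-w^0}_{1,(n,n+1)}=o(1)e^{-\gamma|n|},\\
h_1w=\bar E\,w-\lambda(w_1+w_{-1})+\sum_{n\ne0}o(\lambda)e^{-\gamma|n|}w_n ,
\end{gather*}
where $\bar E$ is the mean energy of the band.
\end{lem}

\begin{proof}
We use the harmonic approximation at a nondegenerate minimum (Simon (1983)). The first two periodic eigenvalues of $h_1$ are $(1+o(1))/\varepsilon$ and $(3+o(1))/\varepsilon$, and $\norm{\psi_0-w^0}_1\to0$ on $(-1/2,1/2)$. In particular $\int_{1/4}^{3/4}\psi_0^2\to0$, so $\lambda\to0$ by the Schwarz inequality.

Let the quasimomentum $q$ satisfy $|\operatorname{Re}q|\le2\pi$ and $|\operatorname{Im}q|\le\gamma+1$. The fibre operator is $h_1-2iq\,d/dr+q^2$. On the circle $|z-1/\varepsilon|=1/\varepsilon$, the product of the last two summands with $(h_1-z)^{-1}$ is $O(\varepsilon^{1/2})$.

The circle therefore encloses one simple eigenvalue $\mathcal E(q)$, analytic in $q$. Its Riesz projection differs from the one at $q=0$ by $o(1)$, as a map from $L^2$ to the norm $\norm\cdot_1$. For real $q$, the min-max principle shows that the second eigenvalue is still $(3+o(1))/\varepsilon$.

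Project $\sum_ne^{iqn}w^0_n$ on this eigenspace, and normalize the resulting Bloch function by $\int_0^1u_qu_{-q}=1$. Then $u_q$ is analytic and $2\pi$-periodic in $q$, $\bar u_q=u_{-q}$ for real $q$, and $\norm{u_q-\sum_ne^{iqn}w^0_n}_1\to0$ on $(-1,1)$. The function $w=(2\pi)^{-1}\int_{-\pi}^\pi u_q\,dq$ generates an orthonormal basis of the band. Shifting the contour gives the first estimate.

Let $f(r)=\lambda\int_{|r|}^1\psi_0^{-2}$ for $|r|\le1$, and $f=0$ elsewhere. Then
\[
(h_1-\mathcal E(0))(f\psi_0)=\lambda\psi_0(0)^{-1}(2\delta_0-\delta_1-\delta_{-1}).
\]
Pairing with $u_q$ gives
\[
(\mathcal E(q)-\mathcal E(0))\int f\psi_0u_q=\lambda(2-2\cos q)\,u_q(0)/\psi_0(0).
\]
We have $0\le f\le1$. Moreover $f\to1$ within $O(\varepsilon^{1/2})$ of $0$, and $f\to0$ within $O(\varepsilon^{1/2})$ of $\pm1$. So $\norm{f\psi_0-w^0}\to0$, and the integral tends to $1$.

The Sobolev inequality gives $u_q(0)/\psi_0(0)\to1$. Thus $\mathcal E(q)-\mathcal E(0)=\lambda(2-2\cos q)+o(\lambda)$ uniformly in the strip, and the second estimate follows by taking Fourier coefficients.
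\end{proof}

For $x\in\Lambda$, let $\varphi_x$ and $\varphi^0_x$ be the products of three translates of $w$, respectively $w^0$, periodized on $\mathbb T_L$. Both families are orthonormal. Let $\mathcal P$ and $\mathcal P^0$ be the projections on their spans, and let $\mathcal Q=1-\mathcal P$.

We subtract the zero-point energy and use $\beta$ as the unit of energy:
\[
h_0=\beta^{-1}(-\Delta+\varepsilon^{-2}W-3\bar E),\qquad h=h_0+2s-1,\qquad g=(\varepsilon\beta)^{-1}.
\]
Then $h_0$ commutes with $\mathcal P$, $\beta\to0$ and $g\to\infty$. Up to a constant, $H_N/\beta$ has one-body part $h$ and pair potential $\alpha'v_L$, where $\alpha'=U\sqrt{\pi\varepsilon/2}$.

To assign the excited states to sites, we embed them in a sum of overlapping Dirichlet boxes. Let $\Box_x=x+(-3/4,3/4)^3$ and $\mathfrak k_x=L^2(\Box_x)$. Define
\[
k_x=h_0+g|\varphi_x^0\rangle\langle\varphi_x^0|
\]
with Dirichlet conditions on $\partial\Box_x$. The box contains one minimum of $W$, so the harmonic approximation gives $k_x\ge g/2$. Since $-\beta^{-1}\Delta\le k_x+Cg$, we also have $k_x\ge-c\beta^{-1}\Delta$. With the Pauli principle, it follows that
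\begin{equation}\label{kin}
g\norm f_1\le Cg^{1/2}\norm{k_x^{1/2}f},\qquad e_x\ge c\,\bigl(gN_x+\beta^{-1}N_x^{5/3}\bigr).
\end{equation}

Choose translates $\chi_x\in C_0^\infty(\Box_x)$ of a fixed function $\chi\ge0$, with $\sum\chi_x^2=1$. Then $\chi_x=1$ on the support of $\varphi_x^0$. With $\mathfrak k=\bigoplus\mathfrak k_x$, define the isometries
\begin{align*}
\iota&:L^2(\mathbb T_L)\to\mathfrak k,&\iota f&=(\chi_xf)_x,\\
J&:L^2(\mathbb T_L)\to\ell^2(\Lambda)\oplus\mathfrak k,&Jf&=\bigl((\langle\varphi_x,f\rangle)_x,\ \iota\mathcal Qf\bigr).
\end{align*}
We call the states in $\operatorname{Ran}J$ \emph{physical}, and those orthogonal to them \emph{auxiliary}.

Let $k=\bigoplus k_x$ and $\mathcal O=\iota\mathcal Q\iota^*$. The auxiliary space is the range of $1-\mathcal O$ in $\mathfrak k$, and we extend $h$ by
\[
\widetilde h=JhJ^*+\bigl(0\oplus(1-\mathcal O)k(1-\mathcal O)\bigr).
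\]
Let $\boldsymbol v$ be multiplication by $\alpha'v_L(r-r')$ on $\mathfrak k\otimes\mathfrak k$. We extend the pair potential by
\begin{equation}\label{R}
\widetilde v=(\mathcal R\otimes\mathcal R)^*\boldsymbol v\,(\mathcal R\otimes\mathcal R),\qquad
\mathcal R(a,f)=f+\sum_x\bigl(a_x-\langle\iota\varphi_x,f\rangle\bigr)\iota\varphi_x .
\end{equation}

One has $\mathcal RJ=\iota$, and $\mathcal R$ maps the auxiliary space into $(\operatorname{Ran}\iota)^\perp$. The projection $\iota\iota^*$ is multiplication by the matrix $(\chi_x\chi_y)$, so it commutes with $\boldsymbol v$ in each variable. Hence $\widetilde v\ge0$ commutes with $JJ^*$ in each variable, and on physical pairs it is $\alpha'v_L$.

Let $\widetilde H$ be the Hamiltonian on Fock space with one-body part $\widetilde h$ and pair interaction $\widetilde v$.

\begin{prop}\label{fits}
For small $\varepsilon$, the operator $\widetilde H+N_0$ satisfies the hypotheses of theorem \ref{lattice}, with $\kappa=\mu/8$ and with $C_0$ depending only on $\mu$.
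\end{prop}

\begin{proof}
We split one-body and two-body operators into blocks, according to the site and the type (low or excited) of each incoming and outgoing particle. The second quantization of a block is a term whose support $X$ has at most four sites.

We have $v_L(r)\le Ce^{-\mu|r|/2}/|r|$, where $|r|$ is the distance on $\mathbb T_L$, and we may take $\gamma$ in lemma \ref{band} as large as we wish. So all the bounds on blocks below hold with an extra factor $e^{-3\kappa\ell(X)/2}$. We leave this factor implicit. It makes the sums defining $\norm\cdot_8$ converge uniformly in $L$.

\emph{One-body part.} The function $2s-1$ equals $1$ at vacant sites and $-1$ at filled ones, and $(s-s(x))\varphi_x=o(1)$. By lemma \ref{band}, the low blocks of $\widetilde h$ give $\sum_xE_x-N_0$ and the nearest-neighbour hopping with amplitude $-t$, up to $o(1)$. The blocks between low and excited states are $o(1)$. These errors go into $F$.

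The difference between the hopping and $t\sum\theta_b$ goes into $B$. Its terms have a doubly occupied site on at least one side. So they vanish on spin-up states, and they satisfy $[G]\le Ct$ and $[G]'\le CtU^{-1/2}\le Ct^5$.

For the excited blocks we use $k\iota=\iota(h_0+g\mathcal P)+\rho$, where
\[
(\rho f)_x=\beta^{-1}[-\Delta,\chi_x]f+g\chi_x(\mathcal P^0-\mathcal P)f .
\]
Thus $k\mathcal O=\iota\mathcal Qh_0\mathcal Q\iota^*+\rho'$ with $\rho'=\rho\mathcal Q\iota^*$. The excited part of $\widetilde h$ is therefore
\[
k+\iota\mathcal Q(2s-1)\mathcal Q\iota^*-\rho'-\rho'^*(1-\mathcal O).
\]
The operators $\iota$, $\iota^*$ and $\mathcal Q$ are bounded for $\norm\cdot_1$, and $\beta^{-1}=g\varepsilon$. So every block $b$ of this expression minus $k$, and its adjoint, satisfies $\norm{bf}\le o(1)g\norm f_1$. By \eqref{kin},
\[
\norm{\dG(b)\psi}^2\le\langle\psi,N_X\,\dG(b^*b)\psi\rangle\le o(1)\langle\psi,gN_XK_X\psi\rangle\le o(1)\norm{M_X\psi}^2 .
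\]
These terms go into $F$.

\emph{Two-body part.} Expand the four factors $\mathcal R$ in \eqref{R}. Choosing the summand $f$ in all four gives the repulsion $V_{xy}\ge0$ between the excited electrons in $\Box_x$ and those in $\Box_y$. It conserves $N_x$ and $N_y$. For $x\ne y$, Hardy's inequality gives
\[
\norm{V_{xy}\psi}\le C\alpha'\norm{N_yN_x^{1/2}\dG(-\Delta_{\Box_x})^{1/2}\psi}\le o(1)\norm{N_yM_x\psi},
\]
which is \eqref{V}.

In every other summand, one of the four legs is a fixed function $\iota\varphi_x$. Since $\alpha'\le CU\varepsilon^{1/2}$, Hardy's inequality yields
\begin{equation}\label{hardy}
\norm{\boldsymbol v(f\otimes f')}\le CU\norm f_1\norm{f'} .
\end{equation}
So these blocks are bounded by $CU$. One of the four field operators in the second quantization refers to a fixed orbital and is bounded. Hence the corresponding terms, and their adjoints, are bounded by $CU(1+N_X)^{3/2}$. By \eqref{kin}, this is $o(1)e_X$ on the states with $N_X\ge1$, because $3/2<5/3$ and $\beta\to0$.

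It remains to consider states with $N_X=0$. Only blocks with two low legs on the same side, at sites $x$ and $y$ say, matter here.

If $x\ne y$, the supports of $\varphi_x^0$ and $\varphi_y^0$ are at distance at least $1/2$, and $\alpha'\to0$. By \eqref{hardy} and lemma \ref{band}, $\boldsymbol v(\iota\varphi_x\otimes\iota\varphi_y)=o(1)$, so these terms go into $F$.

For the same reason, the blocks with four low legs are $o(1)$ unless all four sites coincide. In that case the Gaussian integral gives
\[
\alpha'\iint\varphi_x(r)^2v_L(r-r')\varphi_x(r')^2\,dr\,dr'=\alpha'\sqrt{2/\pi\varepsilon}\,(1+o(1))=U+o(1).
\]
This produces $UD_x$ and another contribution to $F$.

The terms left convert a doubly occupied low orbital into a pair with at least one excited electron, or conversely. We put them in $B$. They vanish on spin-up states. Since $M_X\ge U$ when $D_x=1$, they satisfy $[G]\le C+o(1)$, with $C$ independent of $U$. Since $N_X\ge1$ on one side, \eqref{kin} gives $[G]'=o(1)$.

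Altogether $\norm F_8=o(1)$, $\norm B_8\le C+o(1)$ and $\norm B'_8\le Ct^5+o(1)$, which gives \eqref{hyp}. At fixed particle number and fixed $\varepsilon$, the operators $H_0-\dG(k)$ and $\widetilde H-\dG(k)$ are bounded relative to $K_\Lambda^{1/2}$. Self-adjointness follows from the Kato--Rellich theorem.
\end{proof}

\begin{proof}[Proof of theorem \ref{continuum}]
By proposition \ref{fits} and theorem \ref{lattice}, the lowest energy $E$ of $\widetilde H$ on Fock space is attained on one multiplet, with $N_0$ particles and spin $N_0/2$. The number of auxiliary particles commutes with $\widetilde H$ and with the spin. It therefore has a definite value $n$ on this multiplet.

In that sector, discard the nonnegative pair interactions which involve an auxiliary particle. What remains is the sum of the physical Hamiltonian for $N_0-n$ particles and of the auxiliary one-body energy. The former is at least $E$, being a restriction of $\widetilde H$. The latter is at least $ng/2$. Hence $n=0$.

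On the sector with $N_0$ particles, all physical, $\widetilde H$ is unitarily equivalent to $H_{N_0}/\beta$ plus a constant, and the equivalence preserves the spin. Both assertions now follow from theorem \ref{lattice}.
\end{proof}

\bigskip
\footnotesize
\setlength{\parindent}{0pt}
\setlength{\parskip}{3pt}

Aizenman, M. and Lieb, E. H., ``Magnetic properties of some itinerant-electron systems at $T>0$'', Phys. Rev. Lett. \textbf{65}, 1470--1473 (1990).

Arponen, J., ``Variational principles and linked-cluster exp S expansions for static and dynamic many-body problems'', Ann. Phys. \textbf{151}, 311--382 (1983).

Becker, S., Lin, L. and Stubbs, K. D., ``Exact ground state of interacting electrons in magic angle graphene'', arXiv:2312.15314 (2023).

Bravyi, S., DiVincenzo, D. P. and Loss, D., ``Schrieffer--Wolff transformation for quantum many-body systems'', Ann. Phys. \textbf{326}, 2793--2826 (2011).

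Bravyi, S., Hastings, M. B. and Michalakis, S., ``Topological quantum order: stability under local perturbations'', J. Math. Phys. \textbf{51}, 093512 (2010).

Datta, N., Fern\'andez, R., Fr\"ohlich, J. and Rey-Bellet, L., ``Low-temperature phase diagrams of quantum lattice systems. II'', Helv. Phys. Acta \textbf{69}, 752--820 (1996).

Datta, N. and Kennedy, T., ``Expansions for one quasiparticle states in spin 1/2 systems'', J. Stat. Phys. \textbf{108}, 373--399 (2002).

Dell'Antonio, G. and Tenuta, L., ``Quantum graphs as holonomic constraints'', J. Math. Phys. \textbf{47}, 072102 (2006).

Friesecke, G. and Goddard, B. D., ``Explicit large nuclear charge limit of electronic ground states for Li, Be, B, C, N, O, F, Ne and basic aspects of the periodic table'', SIAM J. Math. Anal. \textbf{41}, 631--664 (2009).

Froese, R. and Herbst, I., ``Realizing holonomic constraints in classical and quantum mechanics'', Commun. Math. Phys. \textbf{220}, 489--535 (2001).

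Harrell, E. M., ``The band-structure of a one-dimensional, periodic system in a scaling limit'', Ann. Phys. \textbf{119}, 351--369 (1979).

Heisenberg, W., ``Zur Theorie des Ferromagnetismus'', Z. Phys. \textbf{49}, 619--636 (1928).

Kirkwood, J. R. and Thomas, L. E., ``Expansions and phase transitions for the ground state of quantum Ising lattice systems'', Commun. Math. Phys. \textbf{88}, 569--580 (1983).

Kohn, W., ``Analytic properties of Bloch waves and Wannier functions'', Phys. Rev. \textbf{115}, 809--821 (1959).

Lieb, E. H., ``Two theorems on the Hubbard model'', Phys. Rev. Lett. \textbf{62}, 1201--1204 (1989).

Lieb, E. H. and Mattis, D., ``Theory of ferromagnetism and the ordering of electronic energy levels'', Phys. Rev. \textbf{125}, 164--172 (1962).

Mielke, A., ``Ferromagnetic ground states for the Hubbard model on line graphs'', J. Phys. A \textbf{24}, L73--L77 (1991).

Nagaoka, Y., ``Ferromagnetism in a narrow, almost half-filled $s$ band'', Phys. Rev. \textbf{147}, 392--405 (1966).

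Shapiro, J. and Weinstein, M. I., ``Tight-binding reduction and topological equivalence in strong magnetic fields'', Adv. Math. \textbf{403}, 108343 (2022).

Simon, B., ``Semiclassical analysis of low lying eigenvalues. I'', Ann. Inst. H. Poincar\'e A \textbf{38}, 295--308 (1983).

Simon, B., ``Fifteen problems in mathematical physics'', in Perspectives in Mathematics, 423--454 (Birkh\"auser, Basel, 1984).

Tanaka, A. and Tasaki, H., ``Metallic ferromagnetism supported by a single band in a multi-band Hubbard model'', J. Stat. Phys. \textbf{163}, 1049--1068 (2016).

Tasaki, H., ``Ferromagnetism in the Hubbard models with degenerate single-electron ground states'', Phys. Rev. Lett. \textbf{69}, 1608--1611 (1992).

Tasaki, H., ``Stability of ferromagnetism in Hubbard models with nearly flat bands'', J. Stat. Phys. \textbf{84}, 535--653 (1996).

Tasaki, H., ``Ferromagnetism in the Hubbard model: a constructive approach'', Commun. Math. Phys. \textbf{242}, 445--472 (2003).

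Tasaki, H., ``Physics and Mathematics of Quantum Many-Body Systems'' (Springer, Cham, 2020).

Thouless, D. J., ``Exchange in solid $^3$He and the Heisenberg Hamiltonian'', Proc. Phys. Soc. \textbf{86}, 893--904 (1965).

Yarotsky, D. A., ``Perturbations of ground states in weakly interacting quantum spin systems'', J. Math. Phys. \textbf{45}, 2134--2152 (2004).

\end{document}
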